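\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}

\title[Real bounds and Feigenbaum universality]{Real bounds and Feigenbaum universality for all critical exponents between one and two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $r$ be any real number with $1<r\le 2$. We prove the Feigenbaum--Coullet--Tresser conjecture for period doubling with critical exponent $r$. The renormalization operator has a unique fixed point. This fixed point is hyperbolic with one unstable direction, and it attracts every infinitely renormalizable $C^3$ map exponentially fast. The Cantor attractors are $C^{1+\alpha}$ rigid, and the cascade of the family $1-a|x|^r$ obeys Feigenbaum's scaling law. Earlier results of this kind for non-even exponents are perturbative. Our contraction estimate uses only real variables and can be checked by hand. In particular, the classical case $r=2$ is obtained without quasiconformal maps and without a computer.
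\end{abstract}

\maketitle

\section{Introduction}

The small-scale geometry of a one-dimensional dynamical system with zero entropy is expected to be determined by its combinatorics and by the orders of its critical points. The usual route to such a statement, due to Sullivan \cite{Su}, has three stages.
\begin{enumerate}
\item Prove \emph{real a-priori bounds}, which make the renormalizations of a map precompact.
\item Prove that renormalization \emph{contracts} each topological class.
\item Deduce that topological conjugacies are smooth on the attractors.
\end{enumerate}
Stages (1) and (3) work for a critical point $|x|^r$ of any real order $r>1$. Stage (2) is normally carried out with holomorphic dynamics, which needs an integer order. Universality, however, is observed for every order, and it is an old problem to find a real-variable argument for stage (2).

For multicritical circle maps, Estevez and de Faria \cite{EdF} showed that real methods give quasisymmetric rigidity for arbitrary real exponents. They pointed to smooth rigidity with non-integer exponents as a wide open problem. Here we take up this problem in the setting where it first arose, the period-doubling cascade. We complete stage (2) by real methods for every exponent $1<r\le2$.

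Let $\cU_r$ be the set of maps $f(x)=\varphi(|x|^r)$ of $[-1,1]$, where $\varphi:[0,1]\to[-1,1]$ is $C^3$, $\varphi'<0$ and $\varphi(0)=1$. Put $\lambda=-f(1)$ and $d=f(\lambda)$. We call $f$ \emph{renormalizable} if $0<\lambda\le d$ and $f(d)\le\lambda$. In that case
\[
Rf(x)=-\lambda^{-1}f(f(\lambda x))
\]
belongs to $\cU_r$. Throughout, renormalization means period doubling. We write $R^nf(x)=\varphi_n(|x|^r)$, and $P(f)$ for the closure of the orbit of $0$.

\begin{mainthm}\label{A}
Let $1<r\le2$. There exist $\eta<1$ and $\alpha>0$, depending only on $r$, with the following properties.
\begin{enumerate}
\item[(i)] $R$ has exactly one fixed point $g(x)=\varphi_*(|x|^r)$ in $\cU_r$, and $\varphi_*$ is real-analytic.
\item[(ii)] If $f\in\cU_r$ is infinitely renormalizable, then $\|\varphi_n-\varphi_*\|_{C^1}=O(\eta^n)$.
\item[(iii)] If $f,\tilde f\in\cU_r$ are infinitely renormalizable, then some $C^{1+\alpha}$ diffeomorphism of the line conjugates $f|_{P(f)}$ to $\tilde f|_{P(\tilde f)}$.
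\end{enumerate}
\end{mainthm}

\begin{mainthm}\label{B}
Let $1<r\le2$.
\begin{enumerate}
\item[(i)] In the Banach space of analytic functions defined in \S\ref{sec:hyp}, the derivative of $R$ at its fixed point is compact. It has a simple real eigenvalue $\delta=\delta(r)>1$, and the rest of its spectrum lies in the open unit disk.
\item[(ii)] Let $f_a(x)=1-a|x|^r$, $1\le a\le2$. There is exactly one infinitely renormalizable parameter $a_\infty$. For each $N\ge1$ there is exactly one $N$ times renormalizable parameter $a_N$ for which $0$ has period $2^{N+1}$. The sequence $\delta^N(a_\infty-a_N)$ has a finite positive limit. In particular,
\[
\lim_{N\to\infty}\frac{a_N-a_{N-1}}{a_{N+1}-a_N}=\delta\ .
\]
\end{enumerate}
\end{mainthm}

These statements make up the picture conjectured by Feigenbaum \cite{F} and by Coullet and Tresser \cite{CT}. For $r=2$, a hyperbolic fixed point was found with computer assistance by Lanford \cite{L1} (see also \cite{EW}). The global theory for even exponents is due to Sullivan \cite{Su}, McMullen \cite{McM} and Lyubich \cite{Ly}.

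For general $r>1$, fixed points were constructed by Epstein \cite{E} and by Martens \cite{M}, and an expanding eigenvalue was studied in \cite{EE,JMS}. These works give neither uniqueness nor hyperbolicity. For non-even exponents, the hyperbolicity theorems we have found in the literature are all perturbative. Collet, Eckmann and Lanford \cite{CEL} treat $r=1+\varepsilon$ with $\varepsilon$ small, near the fixed point. Cruz and Smania \cite{CS}, and Gorbovickis and Yampolsky \cite{GY}, treat analytic maps with $r$ sufficiently close to an even integer, and they allow more general combinatorics. Theorems \ref{A} and \ref{B} cover the whole interval between the first two of these regimes, and use neither of them. Monotonicity in the family $f_a$ is the subject of the recent preprint \cite{BR}, on which we do not rely.

\subsection{Plan of the paper}
In \S\ref{sec:prelim} we describe the inverse branch $\psi=\varphi^{-1}$ by its Schwarzian derivative and by one number, its non-linearity at $0$. In \S\ref{sec:bounds} we show that, in these coordinates, all limits of renormalizations lie in an explicit convex set. The main step is \S\ref{sec:geom}. There we prove that on this set the inverse branch is contracted forwards in time, while the scaling factor $\lambda$ is contracted backwards in time. Both theorems are deduced in \S\ref{sec:proofs}, and \S\ref{sec:final} discusses what is left open.

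\subsection{A remark on the method}
Several ingredients are borrowed. Working with the inverse branch and its Koebe-type inequalities is Epstein's idea \cite{E}. The approximation by compositions of pure powers follows Sullivan \cite{Su} and Martens \cite{M}. Our bi-infinite chains are real versions of McMullen's towers \cite{McM}. Explicit inequalities were used to prove existence of the fixed point in \cite{CE,L2}. What is added here are explicit bounds valid for non-stationary orbits, and the contraction estimate. Complex variables appear only in standard compactness arguments and in the Banach space setting of Theorem \ref{B}. All decimal constants are rounded in the safe direction.

\section{Preliminaries}\label{sec:prelim}

We fix $1<r\le2$ and put
\[
\beta=1-\frac1r\ ,\qquad \gamma=2\beta\in(0,1]\ ,\qquad c=\frac{1-r^{-2}}4\le\frac3{16}\ .
\]

\subsection{The inverse branch}
For $f\in\cU_r$ let $\psi=\varphi^{-1}$. It is decreasing, with $\psi(1)=0$ and $\psi(-\lambda)=1$. If $f$ is renormalizable, the data $(\hat\psi,\lambda')$ of $Rf$ are given by
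\begin{gather}
\hat\psi=\lambda^{-r}\psi\circ u\ ,\qquad u(y)=\left(\frac{\psi(-\lambda y)}{\psi(-\lambda)}\right)^{1/r},\label{rec}\\
\psi(d)=\lambda^r\psi(-\lambda)\ ,\qquad \psi(w)=d^r\psi(-\lambda)\ ,\qquad\text{where } w=\lambda\lambda'\ .\label{par}
\end{gather}

Let $\psi$ be any decreasing $C^3$ diffeomorphism of an interval containing $[0,1]$ onto its image, with $\psi(1)=0$. Let $S\psi$ be its Schwarzian derivative, and put
\[
Q=\tfrac12S\psi\ ,\qquad v=\big(\psi'(0)/\psi'\big)^{1/2}\ ,\qquad v_1=\psi v\ .
\]
Both $v$ and $v_1$ solve $v''+Qv=0$. We define
\[
k=\frac{v'}v\ ,\qquad h=-\frac{v_1'}{v_1}\ ,\qquad p=-\frac{\psi'}\psi=h+k\ ,\qquad \kappa=k(0)\ ,
\]
where $h$ and $p$ are considered for $y<1$ only. Then
\begin{equation}\label{ric}
k'=-Q-k^2\ ,\qquad h'=Q+h^2\ ,\qquad p'=p\,(h-k)\ .
\end{equation}
The pair $(\kappa,Q)$ determines $\psi$ up to a positive factor.

We always write $x=-\lambda y$, $\nu=\lambda/r$ and $z=u(0)$ in connection with \eqref{rec}. The chain rule gives $u'(y)=\nu\,u(y)\,p(x)$ and
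\begin{align}
\hat Q(y)&=\lambda^2\big(Q(x)+c\,p(x)^2\big)+u'(y)^2\,Q(u(y))\ ,\label{recQ}\\
\hat\kappa&=\lambda\Gamma\ ,\qquad \Gamma=\Big(\frac\beta2+\frac{z\,k(z)}r\Big)p(0)-\kappa\ .\label{reck}
\end{align}

\subsection{Distortion tools}

\begin{lemma}\label{tools}
Suppose that $Q\ge0$ on the domain of $\psi$, whose endpoints are $y_-<0$ and $y_+\ge1$. Then $k$ is non-increasing, $p$ is convex, and
\begin{equation}\label{koebe}
-\frac1{y_+-y}\le k\le\frac1{y-y_-}\ ,\qquad h\le\frac1{1-y}\ ,\qquad p\ge\frac1{1-y}-\frac1{y_+-y}\ .
\end{equation}
If $Q\le\mu^2$ on $[y,1]$ and $\mu(1-y)<\pi/2$, then $h(y)\ge\mu\cot\mu(1-y)$. If $Q\le\mu^2<1$ on $[0,1]$ and $\kappa\ge0$, then $k(y)\ge-\mu\tan\mu y$ on $[0,1]$. Finally,
\begin{equation}\label{Gup}
\Gamma\le\frac\beta2+\Big(1-\frac\beta2\Big)\max(-\kappa,0)\ .
\end{equation}
\end{lemma}

\begin{proof}
The functions $v$ and $v_1$ (the latter for $y<1$) are positive and concave. This gives the claims on $k$ and the upper bound for $h$. Since $p$ is a constant multiple of $1/(vv_1)$, it is log-convex.

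The last inequality in \eqref{koebe} is trivial if $y_+=1$. Otherwise, regard $\psi$ as a function of $t=1/(y_+-y)$. It has non-negative Schwarzian on a right half-line, so $|d\psi/dt|^{-1/2}$ is concave and positive, hence non-decreasing. Thus $\psi$ is convex in $t$, and $\psi(y)(y_+-y)/(1-y)$ is non-increasing, as required.

The two bounds involving $\mu$ are Sturm comparison for \eqref{ric}. For \eqref{Gup}, note that $p(0)\le1+\kappa$. If $\kappa<0$, use $k(z)<0$. If $\kappa\ge0$, then $k(z)\le\kappa/(1+\kappa z)$, so $zk(z)p(0)\le\kappa$ and $\Gamma\le\beta(1-\kappa)/2$.
\end{proof}

For a bounded open interval $J=(y_-,y_+)$, let $\cP(J)$ be the following class of non-constant functions on $J$. On each compact subinterval, they are uniform limits of finite compositions of affine maps and of the root $t\mapsto t^{1/r}$, $t>0$.

Such a function extends univalently to $\mathbb C\setminus(\mathbb R\setminus J)$, and it preserves or exchanges the two half-planes. Hence $\cP(J)$ is compact modulo post-composition with affine maps, for locally uniform convergence of all derivatives. Its elements satisfy
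\begin{equation}\label{Qprime}
Q\ge0\ ,\qquad -\frac{4Q}{y-y_-}\le Q'\le\frac{4Q}{y_+-y}\ .
\end{equation}
Indeed, for a finite composition $Q=c\sum_j\big((\log G_j)'\big)^2$, where the $G_j$ are the arguments of the successive roots. Each $\log G_j$ has non-negative Schwarzian, so $|(\log G_j)'|^{-1/2}$ is concave and positive. Hence each term satisfies \eqref{Qprime}.

\subsection{Bounded geometry}
Let $f\in\cU_r$ be infinitely renormalizable, and let $(\psi_n,\lambda_n)$ be the data of $R^nf$. Put $t_n=f^{2^n}(0)=(-1)^n\lambda_0\cdots\lambda_{n-1}$, and let $I_n$ be the closed interval with endpoints $t_n$ and $t_{n+1}$. The intervals $f^j(I_n)$, $0\le j<2^n$, are disjoint and cyclically permuted. We use Sullivan's real bounds; see \cite{Su}, \cite[Thm.~VI.2.1]{dMvS} and, for a real exponent, \cite[Lemma 4.1]{CS}.

\begin{theorem}[Sullivan]\label{sull}
There is $\varepsilon=\varepsilon(r)>0$ such that the following holds for all large $n$. Each $f^j(I_n)$ is the union of two intervals of the cycle of $I_{n+1}$ and a gap, and each of these three has length at least $\varepsilon|f^j(I_n)|$.
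\end{theorem}

Consequently $\lambda_n$ stays away from $0$ and $1$, and
\begin{equation}\label{rb}
\sum_{0\le j<2^n}|f^j(I_n)|\le C\eta^n\ ,\qquad |\varphi_n''/\varphi_n'|\le C\ .
\end{equation}
The second bound follows from the chain rule. Indeed, the intervals $f^j(I_n)$ lying in $I_m\setminus I_{m+1}$ have total length $O(\eta^{n-m}|I_m|)$, and their distance to $0$ is comparable to $|I_m|$. Here and below, $C$ may depend on $f$, while $\eta<1$ depends only on $r$. Both may increase from line to line.

\section{Explicit a-priori bounds}\label{sec:bounds}

\begin{definition}
A \emph{chain} is a sequence $f_n\in\cU_r$ with $f_{n+1}=Rf_n$, indexed by $\mathbb Z$, by $\{n\ge0\}$, or by $\{0,\dots,N\}$ with $N\ge1$, whose data $(\psi_n,\lambda_n)$ satisfy the following conditions.
\begin{enumerate}
\item[(a)] $\Lambda=\sup_n\lambda_n<1$, and each $\psi_n$ extends to an element of $\cP((-\Lambda^{-1},\Lambda^{-2}))$.
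\item[(b)] If there is a first index, then $\psi_0$ is affine. If there is a last index, then $\lambda_N=0$.
\end{enumerate}
\end{definition}

By analyticity, \eqref{rec} holds on $[-1,1]$ along a chain. Put
\[
L=\frac{3r}{3r+7}\in\Big(\frac3{10},\frac6{13}\Big]\ .
\]
Since $L/r=\frac37(1-L)$, for $0<\lambda\le L$ we have
\begin{equation}\label{consts}
\begin{gathered}
L^2\le0.2131,\qquad \nu\Big(1+\frac\gamma8\Big)\le0.3,\qquad \nu\Big(\frac1{1-L^2}+\frac\gamma8\Big)\le0.37,\\
\nu(1+L)\le0.39,\qquad c\lambda=\frac{\gamma(\lambda+\nu)}8\le0.0866\gamma,\qquad c\lambda^2\le0.04\gamma .
\end{gathered}
\end{equation}

Let $\cB$ be the set of decreasing $C^4$ diffeomorphisms $\psi$ of $[-L,1]$ onto their images, taken up to a positive factor, such that $\psi(1)=0$ and
\[
0\le\kappa\le\frac\gamma8\ ,\qquad 0\le Q\le\frac\gamma8\ ,\qquad -\frac{4Q}{L^{-1}+y}\le Q'\le\frac{4Q}{L^{-2}-y}\ .
\]
Every pair $(\kappa,Q)$ satisfying these inequalities occurs, because $v$ is then positive by Sturm comparison. Thus $\cB$ is convex in the coordinates $(\kappa,Q)$.

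\begin{theorem}\label{apriori}
Every chain satisfies $\Lambda<L$ and $\psi_n\in\cB$ for all $n$. Moreover $\kappa_n<\gamma/8$, $Q_n\le0.12\gamma$ on $[-L,1]$, and $\kappa_n>0$ unless $n$ is the first index.
\end{theorem}

\begin{proof}
At a first index $\kappa_0=0$ and $Q_0=0$. Hence suprema over the whole chain can be estimated from \eqref{recQ} and \eqref{reck}. These suprema are finite, by compactness of $\cP$. We proceed in five steps.

\smallskip
(i) \emph{We have $\Lambda\le6/13$ and $\Lambda/r\le0.35$.} Let $t=\Lambda^2$. Integrate the last inequality of \eqref{koebe} from $w$ to $d$. By \eqref{par} and $w\le t$, we get
\begin{equation}\label{first}
\Big(\frac{\lambda_n}{d_n}\Big)^r\le\frac{(1+t)(1-d_n)}{1-td_n}\ .
\end{equation}
The left side is at least $(\lambda_n/d_n)^2$. Letting $\lambda_n$ approach $\Lambda$, we find $d\in[\Lambda,1]$ with
\[
\frac{t(1-td)}{1+t}\le d^2(1-d)\ .
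\]
In particular $d<1$. As a function of $t$, the left side is concave. It exceeds the right side at $t=d^2$. It also does so at $t=36/169$, because $d^2(1-d)+0.038d<0.175<36/205$ on $[0,1]$. As $t\le d^2$, we conclude that $t<36/169$.

Now \eqref{first} gives
\[
\Lambda^r\le(1+t)\max_{0\le d\le1}\frac{d(1-d)}{1-td}=\frac{1+t}{(1+\sqrt{1-t})^2}\le0.341\ ,
\]
whereas $(0.35r)^r\ge\exp(-1/(0.35e))>0.349$.

\smallskip
(ii) \emph{A first bound for the Schwarzian.} By \eqref{koebe}, $\kappa_n\ge-\Lambda^2$. Then \eqref{Gup} gives $\kappa_n\le\Lambda(\frac14+\frac34\Lambda^2)\le0.19$, so $p_n\le1.461$ on $[0,\Lambda^2]$. Also $p_n(-\Lambda)\le1/(1-\Lambda^2)$ by \eqref{koebe}, so $p_n\le1.271$ on $[-\Lambda,0]$ by convexity.

Let $Q_+$ and $Q_-$ be the suprema of all the $Q_n$ on $[0,1]$ and on $[-\Lambda,0]$, and let $M=c\Lambda^2$. Since $u'\le0.35\,p(x)$, formula \eqref{recQ} yields
\[
Q_+\le1.616M+0.214\,Q_-+0.198\,Q_+\ ,\qquad Q_-\le2.135M+0.476\,Q_+\ .
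\]
Hence $Q_+\le3M$. Since $M/r=\frac\beta4\frac\Lambda r(\Lambda+\frac\Lambda r)$, we obtain
\[
Q_+\le0.12\ ,\qquad Q_+/r\le0.214\beta\ .
\]

\smallskip
(iii) \emph{We have $0\le\kappa_n\le\beta\Lambda/2$.} We bound $\Gamma$ from below. If $\kappa\ge0$, Lemma \ref{tools} with $\mu^2=Q_+$ gives $p(0)\ge0.959$ and $k(z)\ge-1.05\,Q_+$. Therefore
\begin{equation}\label{Glow}
\Gamma\ge0.26\beta-\kappa>\beta\Lambda/2-\kappa\ .
\end{equation}
If $\kappa<0$, then $p(0)\le1$, and $1-\Lambda^2\le v\le1$ on $[0,1]$ by concavity. Thus $k(z)\ge-1.28(|\kappa|+Q_+)$, and $\Gamma\ge-0.28|\kappa|$.

Let $\kappa^-=\sup_n\max(-\kappa_n,0)$. By \eqref{Gup}, $\kappa_n\le\beta\Lambda/2+\Lambda\kappa^-$ for all $n$. The two lower bounds now give $\kappa^-\le\Lambda\max(\Lambda,0.28)\,\kappa^-$. Hence $\kappa^-=0$, which proves the claim. Strict positivity of $\kappa_{n+1}$ follows from \eqref{Glow}.

\smallskip
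(iv) \emph{We have $\Lambda<L$.} By \eqref{par},
\[
\lambda^r(1-w)=d^r(1-d)\exp\int_w^d\Big(\frac1{1-y}-p\Big)dy\ .
\]
With $\mu^2=0.12$, the integrand is at most $\mu\tan\mu y+\frac1{1-y}-\mu\cot\mu(1-y)$. This majorant is non-negative, and its integral over $[0,1]$ is $\log(2\mu/\sin2\mu)\le\log1.085$. Therefore
\[
\Lambda^r(1-\Lambda^2)\le1.085\,r^r(r+1)^{-r-1}\ .
\]
The left side increases with $\Lambda\in[0,6/13]$. So it suffices to show that
\[
G(r)=L^r(1-L^2)\,r^{-r}(r+1)^{r+1}>1.085\ .
\]
We have $G(1)=1.092$. With $b=7/3$ and $s=(b-1)/(r+b)$,
\[
\frac{G'}G=\log(1-s)+s+\frac b{(r+b)(2r+b)}\ge\frac1{r+b}\Big(\frac b{2r+b}-\frac{(b-1)^2}{2r+2}\Big)>0\ .
\]

\smallskip
(v) \emph{Conclusion.} Now $\psi_n\in\cP((-L^{-1},L^{-2}))$, so the bounds on $Q_n'$ follow from \eqref{Qprime}. As in (ii), and using (iii), we get $p_n\le\frac1{1-L^2}+\frac\gamma8\le1.396$ on $[-L,L^2]$. By \eqref{recQ} and \eqref{consts},
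\[
\sup_n\ \sup_{[-L,1]}Q_n\le\frac{0.04\cdot1.396^2}{1-0.2131-0.37^2}\,\gamma\le0.12\gamma\ .\qedhere
\]
\end{proof}

\section{Geometry of the renormalization operator}\label{sec:geom}

In this section $\psi\in\cB$, $\lambda\in(0,L]$ and $\lambda'\in[0,L]$ are \emph{independent} variables. We define $\hat\psi$ by \eqref{rec}, and we put
\begin{gather*}
w=\lambda\lambda',\qquad D=\frac{\psi(w)}{\psi(-\lambda)},\qquad d=D^{1/r},\\
\cF(\psi,\lambda,\lambda')=\log\frac{\psi(d)}{\lambda^r\psi(-\lambda)}\ .
\end{gather*}
Then \eqref{par} is equivalent to $\cF=0$. A dot denotes the derivative in an arbitrary direction $(\dot\kappa,\dot Q,\dot\lambda,\dot\lambda')$, taken at fixed $y$. We write
\[
X=|\dot\kappa|\ ,\qquad Y=\sup_{[-L,1]}|\dot Q|\ ,\qquad \ell=\gamma|\dot\lambda|\ .
\]

\subsection{The shape of inverse branches}

\begin{lemma}\label{shape}
Every $\psi\in\cB$ has the following properties.
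\begin{enumerate}
\item[(a)] $-0.131\gamma y\le k\le\gamma/8$ on $[0,1]$, and $0\le k\le0.195\gamma$ on $[-L,0]$.
\item[(b)] $h\ge\frac1{1-y}-0.0425\gamma(1-y)$.
\item[(c)] $v\le9/8$. For $t$ between $0$ and $y$, the ratio $v(t)^2/v(y)^2$ is at most $1.137$ if $y>0$, is at most $1.006$ if $0<y\le L^2$, and lies in $[1,1.16]$ if $y<0$.
\item[(d)] $0.95\le(1-y)p\le1.286$. Moreover $p\le1+\frac\gamma8-0.52|y|$ on $[-L,0]$, and $p\le\frac1{1-L^2}+\frac\gamma8\le1.396$ on $[0,L^2]$.
\item[(e)] $1+yp'/p$ lies in $[0,1]$ on $[-L,0]$, and in $[1,1.277]$ on $[0,L^2]$.
\item[(f)] $0\le2Q+yQ'\le0.386\gamma$. On $[0,L^2]$ the upper bound improves to $0.274\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{tools} with $\mu^2=\gamma/8$. This gives (b) and the first half of (a). It also gives $v(t)/v(y)\le\sec\mu y$ for $0\le t\le y$. By concavity, $v\le1+\kappa y$. For $y<0$, Sturm comparison gives
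\[
0\le k\le\frac{\kappa+\mu\tan\mu|y|}{1-\kappa\mu^{-1}\tan\mu|y|}\le0.195\gamma\ ,\qquad v\ge\cos\mu y-\frac\kappa\mu\sin\mu|y|\ge0.929\ .
\]
So (a)--(c) hold. By \eqref{ric},
\begin{equation}\label{mono}
\big(\log[(1-y)p]\big)'\le-k\le0.131\max(y,0)\ .
\end{equation}
The lower bound in (d) follows from (a) and (b) when $y\ge0$, and then from \eqref{mono} when $y<0$. The upper bounds follow from $p\le\frac1{1-y}+k$. On $[-L,0]$ one uses $\frac1{1-y}\le1-0.684|y|$ and $|k'|\le0.164$. Item (e) follows from $p'/p=h-k$, and (f) from the definition of $\cB$.
\end{proof}

\begin{lemma}\label{ubound}
We have $u'\le0.3$ on $[0,1]$ and $u'\le0.275$ on $[-L,0]$. Also $z\ge0.74$, $u'(0)\le0.236$ and $z\,u'(0)\le0.185$.
\end{lemma}

\begin{proof}
Put $\omega=\nu p(x)$, so that $u'=\omega u$ and $u=\exp\big(-\frac1r\int_{-\lambda}^xp\big)\le1$. By \eqref{consts}, $\omega\le0.3$ for $y\ge0$ and $\omega\le0.37$ for $y\le0$. Likewise $z\ge e^{-0.3}$. For $y\le0$ we have $0\le x\le\lambda L$, and \eqref{mono} together with Jensen's inequality gives
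\[
\int_{-\lambda}^xp\ \ge\ 0.997\,(1-x)p(x)\,\frac{\lambda+x}{1+\lambda/2}\ \ge\ 0.81\,\lambda\,p(x)\ .
\]
Hence $u\le e^{-0.81\omega}$ for $y\le0$. The functions $\omega e^{-0.81\omega}$ and $\omega e^{-1.62\omega}$ increase on $[0,0.37]$, and the remaining bounds follow.
\end{proof}

\begin{lemma}\label{var}
We have $|\dot h|\le0.348(1-y)Y$ on $[0,1)$, and $|\dot h|\le0.365(1-y)Y$ on $[-L,0]$. Moreover $|\dot p(0)|\le X+0.348Y$, and
\[
|\dot p|\le1.006X+0.489Y\ \text{ on }[0,L^2]\ ,\qquad|\dot p|\le1.16X+0.38Y\ \text{ on }[-L,0]\ .
\]
\end{lemma}

\begin{proof}
Differentiating \eqref{ric} and solving the resulting linear equations, we get
\begin{equation}\label{green}
\dot k(y)=\frac1{v(y)^2}\Big(\dot\kappa-\int_0^y\dot Q\,v^2\Big)\ ,\qquad\dot h(y)=-\frac1{v_1(y)^2}\int_y^1\dot Q\,v_1^2\ .
\end{equation}
For $y\le t\le1$ and $\mu^2=1/8$, Lemma \ref{tools} gives
\[
\frac{1-t}{1-y}\le\frac{v_1(t)}{v_1(y)}\le\frac{\sin\mu(1-t)}{\sin\mu(1-y)}\le1\ .
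\]
This yields the bounds for $\dot h$. With Lemma \ref{shape}(c), it also yields those for $\dot p=\dot h+\dot k$ on $[0,L^2]$.

For $y<0$ the two integrals in \eqref{green} partly cancel. On $[y,0]$ the combined kernel lies between $0$ and $1.16-(1-t)^2/(1-y)^2$. So the coefficient of $Y$ is at most
\[
1.16|y|-\frac{1-y}3+\frac{1/3+0.365}{(1-y)^2}\ .
\]
This function is convex, and it is less than $0.38$ at $y=0$ and at $y=-6/13$.
\end{proof}

\subsection{The inverse branch is contracted forwards}

\begin{proposition}\label{forward}
We have
\[
\sup_{[-L,1]}\big|\dot{\hat Q}\big|\le0.15X+0.36Y+0.74\ell\ ,\qquad\big|\dot{\hat\kappa}\big|\le0.28X+0.28Y+0.33\ell\ .
\]
\end{proposition}

\begin{proof}
First,
\[
\frac{\dot u}u=-\frac1r\Big(\int_{-\lambda}^x\dot p+\big(p(-\lambda)-y\,p(x)\big)\dot\lambda\Big)\ .
\]
Hence
\begin{equation}\label{udot}
\Big|\frac{\dot u}u\Big|\le\begin{cases}0.39\,(1.16X+0.489Y)+1.77\,|\dot\lambda|&\text{if }y\le0,\\ 0.3\,(1.16X+0.38Y)+1.125\,|\dot\lambda|&\text{if }y\ge0.\end{cases}
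\end{equation}
Substitute $u'=\nu up(x)$ in \eqref{recQ} and differentiate. We find $\dot{\hat Q}(y)=T_1+\dots+T_5$, where $p$, $p'$ and $\dot p$ are evaluated at $x$, and
\begin{align*}
T_1&=\lambda^2\dot Q(x)+u'^2\,\dot Q(u)\ ,\\
T_2&=2\big(c\lambda^2p+\nu uu'Q(u)\big)\,\dot p\ ,\\
T_3&=u'^2\big(2Q(u)+uQ'(u)\big)\,\dot u/u\ ,\\
T_4&=\lambda\big(2Q(x)+xQ'(x)\big)\,\dot\lambda\ ,\\
T_5&=2\big(c\lambda p^2+r^{-1}uu'p\,Q(u)\big)\big(1+xp'/p\big)\,\dot\lambda\ .
\end{align*}
We bound each factor by \eqref{consts}, \eqref{udot} and the three lemmas above, using also $u,\gamma,r^{-1}\le1$. The result is as follows.
\[
\begin{array}{c|l|l}
 & y\le0\quad(0\le x\le L^2) & y\ge0\quad(-L\le x\le0)\\ \hline
|T_1| & 0.289Y & 0.304Y\\
|T_2| & 0.134X+0.065Y & 0.131X+0.043Y\\
|T_3| & 0.014X+0.006Y+0.053\ell & 0.013X+0.004Y+0.040\ell\\
|T_4| & 0.127\ell & 0.179\ell\\
|T_5| & 0.554\ell & 0.304\ell
\end{array}
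\]
Adding up each column proves the first inequality.

Next, by \eqref{reck} and \eqref{green},
\begin{align*}
\dot{\hat\kappa}={}&\Big[-\frac{\lambda+\nu}2+\nu zk(z)+\frac{\nu zp(0)}{v(z)^2}\Big]\dot\kappa\\
&+\Big(\frac{\lambda\beta}2+\nu zk(z)\Big)\dot h(0)-\frac{u'(0)}{v(z)^2}\int_0^z\dot Q\,v^2\\
&+u'(0)\big(k(z)+zk'(z)\big)\frac{\dot z}z+\Gamma\dot\lambda\ .
\end{align*}
We have $0.555\le zp(0)/v(z)^2\le1.28$ and $\nu\le\lambda$, so the square bracket lies in $[-0.254,\,0.122]$. The second line has modulus at most
\[
(0.153\cdot0.348+0.185\cdot1.137)\,Y\le0.264Y\ .
\]
In the third line, $|k+zk'|\le0.274\gamma$ by \eqref{ric}, and $-\gamma/8\le\Gamma\le\gamma/4$ by Lemma \ref{shape}(a) and \eqref{Gup}. By \eqref{udot}, this line has modulus at most $0.023X+0.008Y+0.323\ell$. The second inequality follows.
\end{proof}

\subsection{The scaling factor is contracted backwards}

\begin{proposition}\label{backward}
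We have $\dot\cF=-A\dot\lambda+B\dot\lambda'+Z$, where $Z$ is linear in $(\dot\kappa,\dot Q)$ and
\[
0<B\le2\ ,\qquad A-B\ge1.78\gamma\ ,\qquad|Z|\le0.47X+0.73Y\ .
\]
\end{proposition}

\begin{proof}
Put $\xi=-\log D=\int_{-\lambda}^wp$ and $E=d\,p(d)/r$. Since $\cF=-\int_{-\lambda}^dp-r\log\lambda$ and $\dot d=-d\,\dot\xi/r$, we find
\begin{gather*}
A=\frac r\lambda+p(-\lambda)-E\big(p(-\lambda)+\lambda'p(w)\big)\ ,\qquad B=E\lambda\,p(w)\ ,\\
Z=-\int_w^d\dot p+(E-1)\int_{-\lambda}^w\dot p\ .
\end{gather*}
By Lemma \ref{shape},
\begin{equation}\label{xi}
0.95\,\frac{\lambda+w}{1+\lambda/2}\le\xi\le-\log(1-L)+0.195\,L(1+L)\ .
\end{equation}
In particular $w<0.472\le D\le d\le\sqrt D$. Put
\[
E_0=\frac d{r(1-d)}=\frac1{r(e^{\xi/r}-1)}\ .
\]
Then $E_0-0.131\gamma d/r\le E\le E_0+\gamma/(8r)$. The function $t/(e^t-1)$ is at most $1-t/2+t^2/12$, and its derivative is at least $-1/2$ for $t>0$. Therefore
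\begin{equation}\label{E}
0<E\le\frac1\xi\ ,\qquad E\le\frac D{1-D}+\frac{3\gamma}8\ .
\end{equation}
With \eqref{xi}, this gives $0<B\le2$. The other two estimates take longer.

\smallskip
(i) \emph{The bound for $A-B$.} Normalize $\psi(-\lambda)=1$. Let
\[
s_0=|\psi'(-\lambda)|=p(-\lambda)\ ,\qquad s_1=|\psi'(w)|=D\,p(w)\ ,\qquad s=\frac{1-D}{\lambda+w}\ ,
\]
so that $s$ is the mean of $|\psi'|$ on $[-\lambda,w]$. We have $A-B=r/\lambda+s_0-EV$, where
\[
V=p(-\lambda)+(\lambda+\lambda')p(w)\le1.53+1.4\lambda'\ .
\]
Using $D=1-(\lambda+w)s$ and $\lambda+w=\lambda(1+\lambda')$, one checks the identity
\[
\frac{D\,V}{1-D}=-s_0+\frac1\lambda+\frac1{1+\lambda'}+\frac{(s_0/s-1)+(\lambda+\lambda')(s_1/s-1)}{\lambda+w}\ .
\]
Since $v$ lies below its tangent at $-\lambda$, we have $s_0/s-1\le(\lambda+w)k(-\lambda)$. Also $s_1/s\le\sec^2\mu w\le1+0.13\gamma w^2$, where $\mu^2=\gamma/8$. So the last fraction is at most $k(-\lambda)+0.012\gamma$. Furthermore,
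\[
2s_0-k(-\lambda)\ge2h(-\lambda)\ge\frac2{1+\lambda}-0.125\gamma\ .
\]
Now use the second bound in \eqref{E}, and note that $\frac1{1+\lambda'}+0.525\lambda'\le1$. We get
\begin{align*}
A-B&\ge\frac{r-1}L+\frac{1-L}{1+L}-0.711\gamma\\
&=\gamma\Big(\frac53+\frac{r-1}2+\frac7{26(r-1)}+\frac{49}{26(6r+7)}-0.711\Big)\ .
\end{align*}
The second and third terms in the bracket add up to at least $\sqrt{7/13}>0.733$, and the fourth exceeds $0.099$. Hence $A-B\ge1.78\gamma$.

\smallskip
(ii) \emph{The bound for $Z$.} Now normalize $\psi'(0)=-1$, so that $\psi'=-v^{-2}$ and $pv^2\psi=1$. By \eqref{ric}, $(v^2\dot p)'=2pv^2\dot h$. Thus
\[
\dot p=\frac{\dot p(0)}{v^2}+\zeta\ ,\qquad\zeta(y)=\frac2{v(y)^2}\int_0^yp\,v^2\,\dot h\ .
\]
The first summand contributes $-\Delta\,\dot p(0)$ to $Z$, where
\[
\Delta=\psi(-\lambda)\big(1-E(1-D)\big)-\psi(d)\ .
\]

We claim that $|\Delta|\le0.47$. Take $\mu^2=1/8$. By Lemma \ref{shape}(c) and the convexity of $v^{-2}$,
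\[
\frac89\le\frac1{p(0)}\le\psi(-\lambda)\le\frac{\tan\mu}\mu+1.08L\le1.55\ ,\qquad0.79\le\frac{\psi(d)}{1-d}\le1.137\ .
\]
Since $1-D\le r(1-d)$, we have $1-E(1-D)\ge\frac78(1-d)$, whence $\Delta\ge-0.36$. In the other direction,
\[
E_0(1-D)=\sqrt{Dd}\ \frac{\sinh(\xi/2)}{r\sinh(\xi/2r)}\ge\sqrt{Dd}\ .
\]
Also $\gamma/r\le1/2$ and $d(1-D)\le\sqrt D(1-D)\le0.385$. Hence
\[
\Delta\le1.55\,\big(1.026-\sqrt{Dd}\,\big)-0.79\,(1-d)\ .
\]
The right side increases with $d\in[D,\sqrt D]$. For $d=\sqrt D$ it decreases with $D\ge0.472$, and at $D=0.472$ it is less than $0.47$. This proves the claim.

It remains to estimate the contribution of $\zeta$. By Fubini's theorem and Lemma \ref{var},
\[
\int_w^d|\zeta|\le2\int_0^1p\,v^2\psi\,|\dot h|=2\int_0^1|\dot h|\le0.348Y\ .
\]
On $[-L,L^2]$ we have $|\zeta(y)|\le2\cdot1.286\cdot0.365\cdot1.16\,|y|Y\le1.09\,|y|Y$. Therefore $\int_{-\lambda}^w|\zeta|\le0.545\,\lambda(\lambda+w)Y$. By \eqref{xi} and \eqref{E}, $|E-1|(\lambda+w)\le1.053-0.473\lambda$. It follows that $|E-1|\int_{-\lambda}^w|\zeta|\le0.211Y$. Altogether,
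\[
|Z|\le0.47\,(X+0.348Y)+0.348Y+0.211Y\le0.47X+0.73Y\ .\qedhere
\]
\end{proof}

\subsection{The contraction inequalities}
We measure distances by
\[
\|\psi-\tilde\psi\|_*=\max\Big(\tfrac43|\kappa-\tilde\kappa|,\ \sup_{[-L,1]}|Q-\tilde Q|\Big)\ ,\qquad|\lambda-\tilde\lambda|_*=\tfrac85\gamma\,|\lambda-\tilde\lambda|\ ,
\]
and we put $\theta=(2+1.75\gamma)/(2+1.78\gamma)<1$.

\begin{corollary}\label{key}
Take two triples in $\cB\times(0,L]\times[0,L]$. Let $\sigma$, $l$, $l'$ be the distances between their three components, and let $\hat\sigma$ be the distance between the two functions $\hat\psi$. Let $\cF$ and $\tilde\cF$ be the two values of $\cF$. Then
\[
\hat\sigma\le\theta\max(\sigma,l)\ ,\qquad l\le\theta\max(\sigma,l')+|\cF-\tilde\cF|\ .
\]
If $\cF=\tilde\cF$, $l>0$ and $\sigma\le l$, then $(\lambda'-\tilde\lambda')/(\lambda-\tilde\lambda)>1$. The same statements hold for tangent vectors.
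\end{corollary}

\begin{proof}
Integrate Propositions \ref{forward} and \ref{backward} along the straight segment, which is allowed by convexity. If $X\le\frac34$, $Y\le1$ and $\ell\le\frac58$, then $|\dot{\hat Q}|\le0.935$ and $\frac43|\dot{\hat\kappa}|\le0.93$. This proves the first inequality. With $A,B,Z$ replaced by their averages over the segment, we have
\[
A(\lambda-\tilde\lambda)=B(\lambda'-\tilde\lambda')+Z-(\cF-\tilde\cF)\ ,\qquad\tfrac85|Z|\le1.75\,\sigma\ .
\]
The other assertions follow, because $A\ge B+1.78\gamma$ and $0<B\le2$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Comparing two chains}
Compare two chains, after any shift of indices, on their common index set. Let $\sigma_n$ and $l_n$ be the distances at level $n$, and let $m_n=\max(\sigma_n,l_n)$. By Theorem \ref{apriori} and Corollary \ref{key}, the $m_n$ are uniformly bounded and
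\begin{equation}\label{two}
\sigma_{n+1}\le\theta\,m_n\ ,\qquad l_n\le\theta\max(\sigma_n,l_{n+1})\ .
\end{equation}
So $m_n\le\theta\max(m_{n-1},m_{n+1})$ at interior indices. Taking a supremum in the first case below, and arguing by induction in the other two, we obtain three facts.
\begin{enumerate}
\item[(C1)] There is at most one chain indexed by $\mathbb Z$.
\item[(C2)] If $\sigma_0=0$, then $m_n=l_n$ and $l_n\le\theta\,l_{n+1}$ for $n\ge0$.
\item[(C3)] If $l_N=0$, then $m_{n}\le\theta\,m_{n-1}$ for $n\le N$.
\end{enumerate}

\subsection{From smooth maps to chains}
We first recall why infinitely renormalizable maps exist. Suppose that $f_a$ is $n$ times renormalizable for $a\in[a',a'']$, with $\lambda_n(a')=0$, $\lambda_n>0$ on $(a',a'']$ and $\lambda_n(a'')=1$. For $n=0$ this holds on $[1,2]$.

For $a$ just above $a'$, the map $R^nf_a$ is renormalizable, with $\lambda_{n+1}$ close to $-1$. At $a''$ it is not renormalizable. At the right end of the first interval of renormalizability we have $\lambda_{n+1}=1$. So the hypothesis holds for $n+1$ on a subinterval. The left endpoints of these nested intervals are parameters $a_N$ as in Theorem \ref{B}, and any point of their intersection is a parameter $a_\infty$.

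Next we extend the inverse branches. Extend $\psi_0$ to a decreasing $C^3$ diffeomorphism of $\mathbb R$ that is affine near infinity; for $f_a$ we take the affine extension. This also extends $f$. With $\lambda_{-1}=\lambda_{-2}=0$, put
\[
J_n=\Big(-\frac1{\lambda_{n-1}},\ \frac1{\lambda_{n-1}\lambda_{n-2}}\Big)\ .
\]
Then \eqref{rec} extends $\psi_n$ to $J_n$, and all roots involved have positive arguments. Indeed, suppose this holds for $n$. Then $u_n$ is defined and positive on $J_{n+1}$. For $n\ge1$ we have $\sup\psi_n=\lambda_{n-1}^{-r}\psi_{n-1}(0)<\lambda_{n-1}^{-r}$, so $u_n(J_{n+1})\subset J_n$. In particular, the renormalizations of $f_{a_N}$ and of $f_{a_\infty}$ form chains.

\begin{lemma}\label{approx}
Let $f\in\cU_r$ be infinitely renormalizable, and let $n\ge2$. Let $T\supset[-1,1]$ be a compact interval whose $\varepsilon$-neighborhood lies in $J_n$. Then there is $\chi_n\in\cP(\operatorname{int}T)$ with $\chi_n(1)=0$ and $|\psi_n-\chi_n|\le C(f,\varepsilon)\,\eta^n$ on $T$.
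\end{lemma}

\begin{proof}
For $0\le j<2^n$, let $F_j$ be the inverse branch of $f^j$ that sends $I_n$ to $f^{2^n-j}(I_n)$. Then
\[
F_{j+1}=\pm(\psi_0\circ F_j)^{1/r}\ ,\qquad\psi_n(y)=|t_n|^{-r}\,\psi_0\big(F_{2^n-1}(t_ny)\big)\ .
\]
We have just seen that the $F_j$ extend diffeomorphically to $t_nJ_n=\operatorname{int}I_{n-2}$. Their images lie in a fixed bounded set, since $|f(x)|>|x|$ for large $|x|$. No point lies in more than four of these images, because $I_{n-2}$ has period $2^{n-2}$. So their total length is bounded.

The Koebe principle \cite[Ch.~IV, \S3]{dMvS} says that an iterate of $f$ has bounded distortion whenever the total length of the iterated intervals is bounded and there is definite space around the image. Thus $F_j|_{t_nT}$ and $\psi_n|_T$ have bounded distortion. By \eqref{rb}, $\sum_j|F_j(t_nT)|\le C\eta^n$, and also $|\psi_n(T)|\le C$.

In the composition defining $\psi_n|_T$, replace each factor $\psi_0|_{F_j(t_nT)}$ by the decreasing affine map with the same image. Give every interval its Poincar\'e metric. Each replacement moves points by $O(|F_j(t_nT)|)$. The roots and the affine maps do not expand these metrics, since their Schwarzians are non-negative. So the new composition is within $C\eta^n$ of $\psi_n$. Subtracting its value at $1$ gives $\chi_n$.
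\end{proof}

\subsection{Proof of Theorem \ref{A}}
(i) Let $f$ be infinitely renormalizable, and let $n_j\to\infty$. After passing to a subsequence, $\lambda_{n_j+m}$ converges for every $m\in\mathbb Z$. By Lemma \ref{approx} and the compactness of $\cP$, we may also assume that each $\psi_{n_j+m}$ converges, locally uniformly on the limit of $J_{n_j+m}$, to a function in $\cP$ of that interval. By Theorem \ref{sull}, the limits form a chain indexed by $\mathbb Z$.

By (C1), this chain is unique, so it equals its own shift. It therefore consists of a single fixed point $g$, with data $(\psi_*,\lambda_*)$, and $\lambda_*<L$. We conclude that $\lambda_n\to\lambda_*$, and that $\psi_n\to\psi_*$ uniformly on $T=[-L^{-1},L^{-2}]$. Every fixed point of $R$ is infinitely renormalizable, so it equals $g$.

\smallskip
(ii) Take $\chi_n$ from Lemma \ref{approx} for this $T$. Then $\chi_n\to\psi_*$ in $C^4[-L,1]$. By \eqref{Qprime} and the strict inequalities in Theorem \ref{apriori}, $\chi_n\in\cB$ for large $n$. Let $\hat\chi_n$ be given by \eqref{rec} applied to $(\chi_n,\lambda_n)$. Since the $\psi_n$ satisfy \eqref{rec} and \eqref{par} exactly, we have
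\[
\cF(\chi_n,\lambda_n,\lambda_{n+1})=O(\eta^n)\ ,\qquad\sup_{[-L,1]}|\hat\chi_n-\chi_{n+1}|=O(\eta^n)\ .
\]
The last difference is bounded in $C^4$. By interpolation it is $O(\eta^{n/4})$ in $C^3$. Put
\[
M_n=\sup_{j\ge n}\max\big(\|\chi_j-\psi_*\|_*,\ |\lambda_j-\lambda_*|_*\big)\ .
\]
Corollary \ref{key} gives $M_n\le\theta M_{n-1}+C\eta^{n/4}$, so $M_n$ decays exponentially. Hence $\varphi_n\to\varphi_*$ exponentially fast in $C^0$. By \eqref{rb} and interpolation, the same holds in $C^1$.

\smallskip
(iii) This step is standard (compare \cite[\S VI.9]{dMvS}), and we include it for completeness. The set $P(R^nf)$ is the union of the images of $P(R^{n+1}f)$ under the two maps $y\mapsto-\lambda_ny$ and $u_n$. These images are separated by a definite gap. The two maps are bounded in $C^2$. They converge exponentially in $C^1$ to those of $g$, which contract by a factor less than $1/2$.

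Thus each $x\in P(f)$ has a binary code. The code selects one branch $b_m$ at each level, and points $x_m$ with $x_0=x$ and $x_m=b_m(x_{m+1})$. Let $H(x)=\tilde x$ be the point of $P(\tilde f)$ with the same code. The map $H$ is increasing and sends $f^j(0)$ to $\tilde f^j(0)$, so it is the conjugacy. We have $|x_m-\tilde x_m|\le C\eta^m$. Hence the product
\[
\Theta(x)=\prod_{m\ge0}\frac{\tilde b_m'(\tilde x_{m+1})}{b_m'(x_{m+1})}
\]
converges, and it is bounded away from $0$ and $\infty$.

Suppose that the codes of $x$ and $y$ first differ at level $n$. Then $|x_n-y_n|\ge C^{-1}$, and $|x_m-y_m|\le C2^{m-n}$ for $m\le n$. The quotient $(\tilde x-\tilde y)/(x-y)$ equals $(\tilde x_n-\tilde y_n)/(x_n-y_n)=1+O(\eta^n)$ times a product of $n$ ratios of difference quotients of $\tilde b_m$ and $b_m$. The $m$-th ratio is $1+O(\eta^m)$, and it is within $O(2^{m-n})$ of the $m$-th factor of $\Theta(x)$. Splitting the product at $m=n/2$, we get
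\[
\frac{H(x)-H(y)}{x-y}=\Theta(x)+O(\eta^{n/2})=\Theta(x)+O(|x-y|^\alpha)
\]
for some $\alpha=\alpha(r)>0$, because $|x-y|$ is at least exponentially large in $-n$. By symmetry in $x$ and $y$, the function $\Theta$ is $\alpha$-H\"older. Whitney's theorem extends $H$ to a $C^{1+\alpha}$ function with derivative $\Theta>0$ on $P(f)$. After a modification in finitely many complementary intervals, it is a diffeomorphism.\qed

\subsection{Proof of Theorem \ref{B}(i)}\label{sec:hyp}
Since $u_*(1)=1$ and $u_*'(1)<1$, we can choose $1<\rho<\rho'<2$ with $u_*(\rho')<\rho$. Let $\mathcal H$ be the real Banach space of bounded holomorphic functions on $\{|y|<\rho\}$ that are real on the real axis and vanish at $1$.

For $\psi\in\mathcal H$ near $\psi_*$, define $\lambda$ by $\psi(-\lambda)=1$, and define $R\psi=\hat\psi$ by \eqref{rec}. The function $u_*$ preserves the half-planes and maps $[-\rho',\rho']$ into $(0,\rho)$. By the Schwarz lemma, it maps $\{|y|<\rho'\}$ into a compact subset of $\{|y|<\rho\}$. So $R$ is analytic near $\psi_*$, and its derivative $DR$ at $\psi_*$ is compact.

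Orbits of $DR$ satisfy \eqref{two}, where $\sigma_n$ and $l_n$ are now the sizes of $(\dot\kappa,\dot Q)$ and of $\dot\lambda$. A vector with $\sigma=l=0$ is zero. Let $W$ be the finite-dimensional spectral subspace of the eigenvalues of modulus at least $1$.

Suppose that some vector of $W$ has $\sigma_0>l_0$. Then \eqref{two} forces $\sigma_{-1}\ge\sigma_0/\theta$ and $\sigma_{-1}>l_{-1}$ for its preimage in $W$. By induction its backward orbit grows exponentially, which is impossible in $W$. Hence $\sigma\le l$ on $W$. The functional $\dot\lambda$ is therefore injective on $W$, and $\dim W\le1$.

On the other hand, the vector $\dot\psi=\psi_*$ has $\sigma_0=0<l_0$. As in (C2), its forward orbit grows at least like $\theta^{-n}$. So $W$ is a line, whose eigenvalue $\delta$ is real with $|\delta|\ge\theta^{-1}$. The sign assertion in Corollary \ref{key} shows that $\delta>1$.\qed

\subsection{Proof of Theorem \ref{B}(ii)}
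The parameters $a_N$ are those for which $\lambda_N=0$. We have already seen that $a_N$ and $a_\infty$ exist. Their uniqueness follows from (C2), since $\lambda_0=a-1$.

Compare the chains of $a_\infty$ and $a_N$, and put $e_n=\psi_n(a_\infty)-\psi_n(a_N)$. By (C2) and the sign assertion in Corollary \ref{key}, we have $a_N<a_\infty$ and
\begin{equation}\label{grow}
C^{-1}\theta^{-n}(a_\infty-a_N)\le l_n=m_n\le C\theta^{N-n}\ .
\end{equation}
All the functions involved are uniformly bounded on $\{|y|<2\}$. By the two-constants theorem, exponential closeness on $[-L,1]$ implies exponential closeness in $\mathcal H$. Thus $\|e_n\|\le C\eta^{N-n}$ and $\|\psi_n(a_\infty)-\psi_*\|\le C\eta^n$. For a large fixed $n_0$ and for $n_0\le n\le N-n_0$, we get
\begin{equation}\label{lin}
e_{n+1}=DR\,e_n+O\big((\eta^n+\eta^{N-n})\|e_n\|\big)\ .
\end{equation}

Let $\pi$ be the unstable coordinate on $\mathcal H$. Use an equivalent norm of the form $\|e\|=\max(|\pi e|,\|e^s\|)$, in which $DR$ contracts the stable part $e^s$. If $n_0$ is large, the cone $\{\|e^s\|\le|\pi e|\}$ is forward invariant under \eqref{lin}, and $\|e_n\|$ does not increase while $e_n$ stays outside it.

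Now $\|e_{n_0}\|\le C(a_\infty-a_N)$, because $\psi_{n_0}(a)$ is analytic in $a$. By \eqref{grow}, $e_n$ must therefore enter the cone by a time $n_1\ge n_0$ that does not depend on the large integer $N$. From then on $\pi e_{n+1}=\delta\,\pi e_n\,(1+O(\eta^n+\eta^{N-n}))$. So for $j\ge n_1$ and $N$ large,
\begin{equation}\label{prod}
\delta^N(a_\infty-a_N)=\delta^{2j}\cdot\frac{a_\infty-a_N}{\pi e_j}\cdot\pi e_{N-j}\cdot\big(1+O(\eta^j)\big)\ .
\end{equation}

Fix $j$ and let $N\to\infty$. The quotient $\pi e_j/(a_\infty-a_N)$ tends to $\pi\,\partial_a\psi_j(a_\infty)$. This limit is non-zero, by \eqref{grow} and the cone condition.

Next, apply (C3) to two finite chains aligned at their last indices. It shows that $\psi_{N-j}(a_N)$ is a Cauchy sequence. Its limit is not $\psi_*$, for otherwise continuity of $R$ would give $0=\lambda_N(a_N)\to\lambda_*$. So $e_{N-j}$ tends to a non-zero vector of the cone, and $\pi e_{N-j}$ has a non-zero limit.

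By \eqref{prod}, the upper and lower limits of $\delta^N(a_\infty-a_N)$ are finite and positive, and their ratio is $1+O(\eta^j)$. Letting $j\to\infty$ completes the proof.\qed

\section{Final comments}\label{sec:final}

Universality is expected for every exponent $r>1$ and every bounded combinatorial type. We have proved it only for period doubling, and only for $1<r\le2$.

The hypothesis $r\le2$ enters only through the numerical estimates of \S\ref{sec:bounds} and \S\ref{sec:geom}. The arguments of \S\ref{sec:proofs} need just two inputs: a convex set containing all chains, and inequalities like those of Corollary \ref{key} on that set. Our constants are far from sharp, so finer estimates should enlarge the interval of exponents. We do not expect this alone to reach all $r$. As $r\to\infty$ the factor $\lambda^2$ in \eqref{recQ} tends to $1$, and one would have to use the signs of the terms that we bounded in absolute value.

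The renormalization of critical circle maps obeys a recursion for the Schwarzian of the same form as \eqref{recQ}. We have not attempted the corresponding estimates, and nothing is claimed here about the rigidity conjecture stated in \cite{EdF}.

\end{document}
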